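\documentclass[10pt]{article}
\usepackage[a4paper,margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\T}{\mathsf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Bulk Delocalization and Quantum Mixing on Band Random Graphs\\ down to the Connectivity Threshold}
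\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The band random graph $G(n,p,m)$ joins each pair of vertices at distance at most $m$ on the $n$-cycle independently with probability $p$. Fix $c>1$, and let $p\ge c\log n/(2m)$ be bounded away from one. We prove that if $m\ge n^{1/2}$, then with high probability every unit eigenvector in the bulk of the adjacency spectrum has all entries at most $n^{-1/2+o(1)}$. For smaller polynomial bandwidths the bound is $m^{-1+o(1)}$. The condition $c>1$ cannot be replaced by any $c<1$, and the exponent $1/2$ is the predicted location of the localization transition. Earlier results at this bandwidth concern centered matrices with dense bands. Ours allows a nonzero mean and logarithmic degrees.

For $m\ge n^{1/2+\varepsilon}$ we also prove quantum ergodicity, and we show that the time-averaged quantum walk from a typical vertex equidistributes by time $n^{\varepsilon}(n/m)^2$. The proofs rest on a local law for percolation on regular graphs with many triangles and a small Green function. It also gives complete bulk delocalization on tori of dimension at least two, at every polynomial range.
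\end{abstract}

\tableofcontents

\section{Introduction}

Once the expected degree of an Erd\H os--R\'enyi graph exceeds $c\log n$ with $c>1$, the graph is connected and every bulk eigenvector of its adjacency matrix is spread over the whole vertex set \cite{ADK1,ADK2}. Does the second statement survive when only nearby vertices can be joined? Connectivity should no longer be enough. On a long thin random graph, interference is expected to trap a quantum particle even though a classical walk visits every vertex.

Chakraborty, Luh and Singh \cite{CLS} studied the band random graph $G(n,p,m)$. They located its connectivity threshold at $p\sim\log n/(2m)$ and determined its spectral gap and hitting times. As further problems they pointed to the bulk and upper edge of the adjacency spectrum, and to the mixing of quantum walks. The upper edge was treated for fixed $p$ in \cite{CL}. This paper treats the bulk. Random band matrices are predicted to have localization length of order $m^2$ \cite{FM}. We prove the corresponding lower bound, up to a factor $n^{o(1)}$, all the way down to the connectivity threshold.

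The main obstacle is the lack of a good small parameter. Near the threshold, the normalized matrix entries have size $(\log n)^{-1/2}$, and some degrees differ from their mean by a constant factor. The resolvent has to be followed through order $\log n$ spectral scales, so errors of size $(\log n)^{-1/2}$ cannot be added up. We find an inequality in which they act only multiplicatively, at a total cost of $n^{o(1)}$.

\subsection{Model and notation}

The \emph{host} is a $D$-regular simple graph on a set $V$ of $n$ vertices. Let $S$ be its adjacency matrix divided by $D$, and let $N(a)$ be the set of host neighbours of $a$. Keep each host edge independently with probability $p$. Write $A$ for the resulting adjacency matrix and $\deg(x)$ for the degrees, and put
$$
\mu:=Dp,\qquad H:=\frac{A}{\sqrt{Dp(1-p)}},\qquad G(z):=(H-z)^{-1}.
$$
The matrix $H$ is not centered. We always assume, for fixed $c>1$ and $\kappa\in(0,1)$, that
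\begin{equation}\label{eq:p}
\frac{c\log n}{D}\le p\le1-\kappa .
\end{equation}
The \emph{torus of range $m$} is the host on $\Z_L^d$, with $n=L^d$ and $2m<L$, in which vertices at $\ell^\infty$-distance between $1$ and $m$ are adjacent. For $d=1$ the random subgraph is $G(n,p,m)$.

For $|E|<2$, let $\omega=\omega(E):=(-E+i\sqrt{4-E^2})/2$ be the boundary value of the Stieltjes transform of the semicircle law. Thus $|\omega|=1$ and $E+\omega=-1/\omega$. The geometry of the host enters through the Green function
$$
R(\eta):=\max_a\bigl[S(I-S+\eta)^{-1}S\bigr]_{aa}.
$$

We write $\ell:=\log n$. An event has \emph{high probability} if its probability tends to one. It has \emph{overwhelming probability} if its complement has probability $O(n^{-k})$ for every fixed $k$. Constants in $C$, $O(\cdot)$ and $\lesssim$ depend only on the fixed parameters of the theorems. A small constant $\delta$ is introduced later, and dependence on it is always shown by a subscript.

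\subsection{Main results}

\paragraph{Delocalization.}
Our first result bounds every entry of every bulk eigenvector.

\begin{theorem}[Bulk delocalization]\label{thm:deloc}
Fix $d\ge1$ and $\varepsilon\in(0,1/2)$. Let the host be the torus of range $m\ge n^\varepsilon$, and assume \eqref{eq:p}. With high probability, every unit eigenvector $\chi$ of $H$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies
$$
\|\chi\|_\infty^2\le\frac{n^{\varepsilon}}{\min\{n,m^2\}}\quad\text{if }d=1,
\qquad\qquad
\|\chi\|_\infty^2\le\frac{n^\varepsilon}{n}\quad\text{if }d\ge2 .
$$
\end{theorem}

In particular, $G(n,p,m)$ is completely delocalized in the bulk when $m\ge\sqrt n$. If $p=c\log n/(2m)$ with $c<1$, there are isolated vertices with high probability \cite{CLS}, and each supports an eigenvector with eigenvalue zero. So for $m\ge\sqrt n$, complete delocalization of the bulk has the same sharp threshold as connectivity. We do not prove localization for $m\ll\sqrt n$.

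\paragraph{Quantum mixing.}
The time-averaged transition kernel of the continuous-time quantum walk is
$$
\Pi_\tau(x,y):=\frac1\tau\int_0^\infty e^{-t/\tau}\bigl|e^{-itH}(x,y)\bigr|^2\,dt .
$$

\begin{theorem}[Equidistribution by the classical relaxation time]\label{thm:mix}
Fix $\varepsilon\in(0,1/2)$. Consider $G(n,p,m)$ with $n^{1/2+\varepsilon}\le m<n/2$, and assume \eqref{eq:p}. For any deterministic sets $B=B_n\subseteq\Z_n$ and any orthonormal eigenbasis $(\chi_i)$ of $H$, both
$$
\sup_{\tau\ge n^\varepsilon(n/m)^2}\ \frac1n\sum_x\Bigl(\Pi_\tau(x,B)-\frac{|B|}n\Bigr)^2
\qquad\text{and}\qquad
\frac1n\sum_i\Bigl(\sum_{x\in B}|\chi_i(x)|^2-\frac{|B|}n\Bigr)^2
$$
tend to zero in probability.
\end{theorem}

The time $(n/m)^2$ is the order of the classical relaxation time found in \cite{CLS}. It is shorter than the inverse eigenvalue spacing, which has order $n$, and the proof uses no information about spacings. The theorem concerns a prescribed set and most starting vertices. It is not a bound in total variation.

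\paragraph{The local law.}
Both theorems rest on the following result, which needs no symmetry of the host.

\begin{theorem}[Local law]\label{thm:local}
Fix $\alpha,\varepsilon\in(0,1)$ and assume \eqref{eq:p}. Suppose that each host edge lies in at least $\alpha D$ triangles, and that
\begin{equation}\label{eq:mean}
\max_a\bigl[\min\{1,\mu S^2\}\bigr]_{aa}\le n^{-\varepsilon},
\end{equation}
where the minimum is defined by functional calculus. With high probability,
\begin{gather*}
\max_{x,y}\Bigl|G_{xy}+\frac{\mathbf 1_{x=y}}{E+\omega\deg(x)/\mu}\Bigr|=o(1),
\qquad
\max_a\sum_xS_{ax}|G_{xx}-\omega|=o(1),\\
\max_x|G_{xx}|\lesssim1,\qquad
\max_{a,x}\sum_yS_{ay}|G_{xy}|^2\le n^{\varepsilon/10}R(\eta),
\end{gather*}
uniformly over all $z=E+i\eta$ with $|E|\le2-\kappa$, $0<\eta\le n^{-\varepsilon}$ and $R(\eta)\le n^{-\varepsilon}$.
\end{theorem}

Condition \eqref{eq:mean} says that $\E H$ is small on most directions. It is automatic when $p\le n^{-\varepsilon}$, because $(\mu S^2)_{aa}=p$. On tori of polynomial range it holds for every $p$, with a suitable $\varepsilon$.

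\subsection{Proof strategy}

\paragraph{An electrical network.}
We run a martingale from $\E H$ to $H$ in which edges flip at random, and we lower the imaginary part $\eta$ of the spectral parameter at the same time. The numbers $\eta|G_{xy}|^2$ are conductances on $V$. We add a small multiple of the host network and a small mass, and we follow the energy of the potential generated by a spread-out source. This energy dominates the local averages of $|G_{xy}|^2$. The leading terms in its drift cancel or have a favourable sign. The errors caused by sparsity are at most a small constant times the maximal energy per spectral scale.

\paragraph{The diagonal entries.}
Errors would accumulate if we followed $G_{xx}$ along the process. Instead, we recover $G_{xx}$ afresh at each time from the Schur complement formula, using the energy bound to control the off-diagonal terms. The mean $\E H$ is handled by adding one row to the resolvent blocks that we track.

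\paragraph{Quantum mixing.}
The same energy inequality applies to a source of mean zero. In that case it gives the sharp leading constant, which forces the walk to forget its starting point.

\subsection{Context and related work}

Yau and Yin \cite{YY} proved bulk delocalization for Gaussian block band matrices of width $n^{1/2+\varepsilon}$. Erd\H os and Riabov \cite{ER} extended this to general centered entries whose moments are bounded after normalization. Higher dimensions are treated in \cite{DYYY2,DYYY3,LY}, and Drogin \cite{Drogin} proved localization below width $\sqrt n$ for regular entry distributions. For their models, \cite{YY,ER} give much more than we do, including quantitative error bounds and universality. They do not cover band random graphs. Here the mean has norm at least $\sqrt\mu$, and the normalized entries have fourth moment of order $1/p$, which can be as large as $m/\log n$.

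For the complete host, delocalization at logarithmic degree is due to He, Knowles and Marcozzi \cite{HKM} and to Alt, Ducatez and Knowles \cite{ADK1,ADK2}. Quantum mixing on Erd\H os--R\'enyi graphs was studied through eigenvalue gaps in \cite{CLR}.

Several of our ingredients come from earlier work. The motion of the spectral parameter is the characteristic flow used in \cite{vSW,DY,YY}. Following the inverse of the Laplacian with weights $\eta|G_{xy}|^2$ is an idea from the preprint \cite{OAI} on the Anderson model; see the account and further development by Yang and Yin \cite[Section~1.2]{YaYi}. Lai and Yang \cite{LY} showed how to close a resolvent flow with operator and Hilbert--Schmidt norms of blocks. The division into typical and atypical vertices follows \cite{ADK1}, and Lemma~\ref{lem:ld} is in the spirit of \cite{HKM}. The main new step is Proposition~\ref{prop:energy}, a one-sided energy inequality for a jump process. It requires only that the entries and the error in the averaged local law be small constants. Our proofs do not use any local law from the literature.

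\paragraph{Organization.}
Section~\ref{sec:prelim} collects standard tools, and Section~\ref{sec:process} sets up the process. Sections~\ref{sec:static} and~\ref{sec:energy} contain the fixed-time estimate and the energy inequality. Section~\ref{sec:deloc} proves Theorems~\ref{thm:local} and~\ref{thm:deloc}, and Section~\ref{sec:mix} proves Theorem~\ref{thm:mix}. Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Resolvent identities}

We use $\ip xy=\sum_ix_i\bar y_i$, and $\|\cdot\|$ denotes the Euclidean or operator norm. For a vector $w$, let $\hat w$ be the diagonal matrix with entries $w_x$. A single subscript on a matrix denotes a column, so $S_a$ is the uniform distribution on $N(a)$.

Let $G$ be the resolvent of a real symmetric matrix $H$ with zero diagonal, at a point $z$ with $\im z=\eta>0$. Then $G$ is symmetric, $\|G\|\le1/\eta$, and Ward's identity reads $G\bar G=\im G/\eta$. For $U\subseteq V$, let $G^{(U)}$ be the resolvent of the minor on $V\setminus U$, extended by zero. The Schur complement formulas are
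\begin{gather}
G^{(U)}=G-G_{\cdot U}(G_{UU})^{-1}G_{U\cdot},\qquad
\bigl[(G_{UU})^{-1}\bigr]_{xx}=-z-H_x^\T G^{(U)}H_x\quad(x\in U),\label{eq:schur}\\
Ge_x=G_{xx}\bigl(e_x-G^{(x)}H_x\bigr).\label{eq:column}
\end{gather}

\subsection{Concentration inequalities}

We use two martingale inequalities. The first is due to Pinelis \cite[Theorem~3.4]{Pinelis}. Suppose a martingale in a Hilbert space starts at zero, has increments of norm at most $L$, and has conditional second moments summing to at most $\sigma^2$. Then its norm reaches $r$ with probability at most $2(e\sigma^2/(rL))^{r/L}$.

The second is the matrix Freedman inequality \cite[Corollary~1.3]{Tropp}. We apply it to compensated jumps of a finite Markov chain with bounded rates. That form follows by discretizing time; see also \cite{BGM}. Suppose such a martingale $Y_t$ starts at zero, takes values in matrices with at most $n+1$ rows and columns, and has jumps of norm at most $L$. Suppose also that the compensators of $\sum\Delta Y\Delta Y^*$ and $\sum\Delta Y^*\Delta Y$ have norm at most $\sigma^2$. Then $\sup_t\|Y_t\|\ge r$ has probability at most $2(n+1)\exp(-r^2/(2\sigma^2+2Lr/3))$. In particular,
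\begin{equation}\label{eq:freedman}
\sup_t\|Y_t\|\le(\sigma+L)\ell^2\quad\text{with overwhelming probability.}
\end{equation}

\begin{lemma}[Sparse linear and quadratic forms]\label{lem:ld}
Fix $\gamma'>0$. Let $X_1,\dots,X_D$ be independent and centered, with $|X_b|\lesssim\ell^{-1/2}$ and $\E X_b^2\le1/D$. Each of the following holds with overwhelming probability.
\begin{enumerate}
\item If $y_b$ are deterministic vectors with $\|y_b\|\le1$ and $D^{-1}\sum_b\|y_b\|^2\le n^{-\gamma'}$, then $\|\sum_bX_by_b\|\le\ell^{-1/4}$.
\item If $(y_{bb'})$ is deterministic and symmetric, $|y_{bb'}|\le1$, and $D^{-1}\sum_{b'}|y_{bb'}|^2\le n^{-\gamma'}$ for every $b$, then $|\sum_{b\ne b'}X_bX_{b'}y_{bb'}|\le2\ell^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is Pinelis's inequality with $L=C\ell^{-1/2}$ and $r=\ell^{-1/4}$. For the second, the sum equals $2\sum_bX_bY_b$, where $Y_b=\sum_{b'<b}X_{b'}y_{bb'}$. The first part gives $\max_b|Y_b|\le1$. Applied to the vectors $n^{\gamma'/4}D^{-1/2}(y_{bb'}\mathbf 1_{b>b'})_b$, it also gives $D^{-1}\sum_b|Y_b|^2\le n^{-\gamma'/2}$. Stop the martingale $\sum_bX_bY_b$ just before one of these bounds fails, and apply Pinelis's inequality again.
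\end{proof}

\subsection{Estimates for the host}

\begin{lemma}[Stability]\label{lem:stab}
Under the triangle hypothesis, $\|(I-t\omega^2S)^{-1}\|_{\infty\to\infty}\lesssim1$ for $t\in[0,1]$ and $|E|\le2-\kappa$.
\end{lemma}

\begin{proof}
Put $\zeta=t\omega^2$. Then $|\zeta|\le1$ and $|1-\zeta|=|\bar\omega-t\omega|\ge\im\omega$. The matrix $S^2-\alpha S$ has nonnegative entries, so
$$
\|S+\zeta S^2\|_{\infty\to\infty}\le|1+\alpha\zeta|+1-\alpha\le2-c'
$$
for a constant $c'>0$. If $y=\zeta Sy+r$, then also $y=\zeta^2S^2y+\zeta Sr+r$. Averaging the two equations gives $\|y\|_\infty\le(1-c'/2)\|y\|_\infty+2\|r\|_\infty$.
\end{proof}

\begin{lemma}[Tori]\label{lem:torus}
For large $m$, the torus of range $m$ satisfies the triangle hypothesis with $\alpha=2^{-d-1}$, and the left side of \eqref{eq:mean} is $O(D^{-1/4})$. For $0<\eta\le1$,
$$
R(\eta)\lesssim\frac1{n\eta}+\min\Bigl\{\frac n{m^2},\frac1{m\sqrt\eta}\Bigr\}\quad(d=1),
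\qquad
R(\eta)\lesssim\frac1{n\eta}+\frac{\ell}{m^2}\quad(d\ge2).
$$
For $d=1$, the nonzero eigenvalues of $I-S$ are $\gtrsim m^2/n^2$.
\end{lemma}

\begin{proof}
Adjacent vertices have at least $(m+1)^d-2$ common neighbours. The eigenvalues of $S$ are
$$
\mathsf s(k)=\frac{(D+1)\prod_{j}\phi(k_j)-1}{D},\qquad
\phi(j)=\frac1{2m+1}\sum_{|r|\le m}\cos\frac{2\pi jr}L,\qquad -\frac L2<k_j\le\frac L2 .
$$
The Dirichlet kernel satisfies $1-|\phi(j)|\gtrsim\min\{1,m^2j^2/L^2\}$ and $|\phi(j)|\lesssim L/(m|j|)$. Each diagonal entry of a function of $S$ is an average over $k$.

The second bound shows that $|\phi|^{1/2}$ has average $O(m^{-1/2})$. Hence $\min\{1,\mu\mathsf s^2\}\le D^{1/4}|\mathsf s|^{1/2}$ has average $O(D^{-1/4})$. The first bound gives $1-\mathsf s(k)\gtrsim\min\{1,m^2|k|^2/L^2\}$. In $R(\eta)$, the frequencies $|k|>L/m$ therefore contribute $O(n^{-1}\tr S^2)=O(1/D)$. The others contribute $O\bigl(n^{-1}\sum_{|k|\le L/m}(m^2|k|^2/L^2+\eta)^{-1}\bigr)$, which gives the stated bounds.
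\end{proof}

\section{The edge-flip process}\label{sec:process}

From now on, assume the hypotheses of Theorem~\ref{thm:local}, and fix a point $E+i\eta_*$ in its spectral domain. Put $s:=\im\omega\gtrsim1$ and
$$
R:=R(\eta_*),\qquad\gamma:=\varepsilon/20,\qquad\rho:=n^\gamma R,\qquad\psi:=n^{2\gamma}R,\qquad\theta:=n^{3\gamma}R.
$$
The definition of $R$ gives $R\ge1/(3D)$ and $R\ge1/(n\eta_*)$. Since $R\le n^{-20\gamma}$, for large $n$ we have
\begin{equation}\label{eq:scales}
D\ge n^{\varepsilon}/3,\qquad\eta_*\ge1/n,\qquad\theta^{3/2}\ell^3\le n^{-5\gamma}R.
\end{equation}

\subsection{A martingale from the mean to the graph}

We may assume $|p-1/2|\ge n^{-3}$. Otherwise, replace $p$ by $1/2-n^{-3}$. The two graphs can be coupled to agree with high probability, and the change of normalization alters $G$ by $O(n^{-3})$. For $0\le t\le1$, set
$$
q_t^2:=(2p-1)^2+4p(1-p)t,\qquad\nu_t:=\frac{p(1-p)}{q_t^2},\qquad h_t:=\frac{q_t}{\sqrt{Dp(1-p)}}.
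$$
Then $\nu_th_t^2=1/D$, $\nu_t\le n^6$, and $0<h_t\le h_1\lesssim\ell^{-1/2}$.

Give each host edge $e$ a spin $\sigma_e(t)\in\{\pm1\}$ that starts at the sign of $2p-1$ and flips at rate $\nu_t$, independently of the other spins. Let $H_t$ have entry $(h_1+h_t\sigma_e(t))/2$ on $e$, and zero on all other pairs. Since $\dot q_t=2\nu_tq_t$, this is a martingale. It starts at
$$
M:=\E H=(\mu/(1-p))^{1/2}S,
$$
and $H_1$ has the law of $H$. The matrix $X:=H_t-M$ has independent centered entries, up to symmetry, with $\E X_{ab}^2=tS_{ab}$ and $|X_{ab}|\le h_1$. Write $\tilde d_x(t):=\sum_bX_{xb}^2$.

\begin{lemma}[Degrees along the process]\label{lem:deg}
There are constants $0<c_0\le1\le C_0$ such that the following hold with high probability. No two flips occur within time $n^{-30}$ of each other. For all $x$ and all $t$ in the grid $n^{-30}\Z\cap[0,1]$,
\begin{equation}\label{eq:deg}
c_0\le\tilde d_x(t)+1-t\le C_0 .
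\end{equation}
Finally, $\tilde d_x(1)=\deg(x)/\mu+o(1)$ uniformly in $x$.
\end{lemma}

\begin{proof}
The first claim holds because the total flip rate is at most $n^8$. If $\mu\ge\ell^2$, Bernstein's inequality gives $\tilde d_x(t)=t+o(1)$ and $\deg(x)/\mu=1+o(1)$ with overwhelming probability.

Suppose $\mu<\ell^2$, so that $p\to0$. Let $\deg_t(x)$ count the positive spins at $x$. Then $\tilde d_x(t)=(1+O(p))\deg_t(x)/\mu+O(p)$. The flips at $x$ form a Poisson process of rate $(1+O(p))\mu$. By Chernoff's bound, with high probability every vertex has $O(\mu)$ flips. Also,
$$
\mathbb P(\deg(x)\le y\mu)\le\exp\bigl(-\mu(1-y+y\log y)\bigr)\qquad(0<y<1).
$$
Since $c>1$, there is $c_1>0$ such that all final degrees exceed $2c_1\mu$ with high probability. For small $c_2>0$, the probability that $x$ has $c_1\mu$ or more flips in $[1-c_2,1]$ is at most $(2ec_2/c_1)^{c_1\mu}\le n^{-2}$. Thus $\deg_t(x)\ge c_1\mu$ for all $x$ and all $t\ge1-c_2$. For smaller $t$, use $1-t\ge c_2$.
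\end{proof}

\subsection{The resolvent network and good states}

Let
$$
z_t:=E+i\eta_*+(1-t)\omega,\qquad\eta_t:=\im z_t,\qquad G_t:=(H_t-z_t)^{-1}.
$$
Then $\int_t^1s\,dt'/\eta_{t'}=\log(\eta_t/\eta_*)\le\log(2n)$. We usually omit the index $t$, and we write
$$
u_a:=Ge_a,\qquad v_x:=\im G_{xx},\qquad T_{xy}:=|G_{xy}|^2,\qquad P:=\eta T.
$$
Ward's identity says that $P\mathbf 1=v$.

Fix a small constant $\delta>0$. We identify a symmetric matrix with its quadratic form. Define the Laplacians $\Lambda:=\hat v-P$ and $\cE:=I-S$, so that
$$
\Lambda(w)=\frac12\sum_{x,y}P_{xy}(w_x-w_y)^2=\frac\eta2\bigl\|[\hat w,G]\bigr\|_\HS^2 .
$$
Our network is
$$
Q:=\Lambda+\delta\cE+\lambda I,\qquad\lambda:=\delta\eta_*/\eta\le\delta .
$$
The matrix $Q$ is positive definite and strictly diagonally dominant, with nonpositive off-diagonal entries. Hence $Q^{-1}$ has nonnegative entries. Let $\cP:=\{(S_a+S_b)/2:a,b\in V\}$, and define the maximal energy
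$$
\Phi:=\max_{g\in\cP}\Bigl(\ip g{Tg}+\frac1\eta\ip{Pg}{Q^{-1}Pg}\Bigr).
$$
In particular, every entry of $STS$ is at most $2\Phi$.

Let $W_a$ be the $(n+1)\times n$ matrix obtained from $\hat S_a^{1/2}$ by appending the row $(n^{10\gamma}R)^{1/2}M_a^\T$. Put
$$
\Psi:=\max_{a,x}\|W_au_x\|^2,\qquad\Xi:=\max_{a,b}\|W_aGW_b^\T\|.
$$
Every entry of $ST$ is at most $\Psi$. Choose a constant $K\ge4$ such that $|1/\zeta|\le K/2$ and $\im(-1/\zeta)\ge2/K$ whenever $\zeta=z_t+\omega\tilde d_x(t)$ and \eqref{eq:deg} holds. This choice does not depend on $\delta$.

\begin{definition}
The state at time $t$ is \emph{good} if $\Phi\le\rho$, $\Psi\le\psi$, $\Xi\le\theta$, and, for all $a$ and all $x\ne y$,
$$
|G_{xx}|\le K,\qquad v_x\ge\frac1K,\qquad|G_{xy}|\le\delta,\qquad\sum_xS_{ax}|G_{xx}-\omega|\le\delta .
$$
\end{definition}

\begin{lemma}[The initial state]\label{lem:init}
At time zero, $G=\omega I+o(1)$ entrywise and $\Phi+\Psi+\Xi\lesssim_\delta R$. In particular, the state is good.
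\end{lemma}

\begin{proof}
We have $\|G\|\le1/s$ and $\|M_a\|\lesssim1$. Since $|y/(y-z_0)|^2\lesssim\min\{1,y^2\}$ for real $y$, condition \eqref{eq:mean} gives $\|GM_a\|\lesssim n^{-10\gamma}$. These bounds and $1/D\le3R$ give $\Psi+\Xi\lesssim R$. The entrywise claim follows from $Ge_x=(GM_x-e_x)/z_0$ and $-1/z_0=\omega+O(\eta_*)$.

For $g\in\cP$ we have $\ip g{Tg}\lesssim\|g\|^2\le1/D$. Write $Pg=\hat vg-\Lambda g$. Since $Q\succeq\Lambda$, we have $\ip{\Lambda g}{Q^{-1}\Lambda g}\le\Lambda(g)\lesssim1/D$. Since $Q^{-1}$ has nonnegative entries and $Q\succeq\frac\delta2(\cE+\eta_*)$,
$$
\ip{\hat vg}{Q^{-1}\hat vg}\le K^2\ip g{Q^{-1}g}\le2K^2R/\delta .\qedhere
$$
\end{proof}

\section{The local law at a fixed time}\label{sec:static}

Fix a deterministic time $t$. Let $\cW$ be the event that \eqref{eq:deg} holds at time $t$ and that, for all $a,b,x,y$,
$$
|G_{xy}|\le2K,\quad v_x\ge\frac1{2K},\quad\sum_xS_{ax}|G_{xx}-\omega|\le2\delta,\quad
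\Psi\le2\psi,\quad\Xi\le\theta,\quad(STS)_{ab}\le\rho .
$$

\begin{proposition}[Improvement of the entrywise bounds]\label{prop:static}
Let $\delta$ be small enough. With overwhelming probability, either $\cW$ fails or
$$
\max_a\sum_xS_{ax}|G_{xx}-\omega|=o(1),\qquad
\max_{x,y}\Bigl|G_{xy}+\frac{\mathbf 1_{x=y}}{z_t+\omega\tilde d_x}\Bigr|=o(1),\qquad
\Psi=o(\psi).
$$
The estimates are uniform in $t$, $E$ and $\eta_*$.
\end{proposition}

\begin{proof}
\emph{Step 1: minors.}
Put $k:=\lceil\ell\rceil$. Call $U$ \emph{separated} if $|U|\le k$ and $|G_{xy}|\le n^{-\gamma}$ for distinct $x,y\in U$. On $\cW$, a separated set satisfies $\|(G_{UU})^{-1}\|\lesssim1$, and
\begin{equation}\label{eq:sep}
\bigl[(G_{UU})^{-1}\bigr]_{xx}=1/G_{xx}+O(kn^{-\gamma})\qquad(x\in U).
\end{equation}
Also, $\|W_aG_{\cdot U}\|_\HS^2\le2k\psi$ and $\|W_aG\hat S_b^{1/2}\|_\HS^2\le(STS)_{ab}+\Xi^2\lesssim\rho$. The first formula in \eqref{eq:schur} therefore gives $\sum_bS_{ab}|G^{(U)}_{bb}-G_{bb}|\lesssim k\psi$, together with
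\begin{equation}\label{eq:minor1}
\sum_bS_{ab}|G^{(U)}_{bb}|^2\lesssim1,\qquad\|W_aG^{(U)}W_b^\T\|\lesssim\theta,\qquad\|W_aG^{(U)}\hat S_b^{1/2}\|_\HS^2\lesssim\rho .
\end{equation}
Using the appended row in the middle bound, we get
\begin{equation}\label{eq:minor2}
|M_x^\T G^{(U)}M_x|\lesssim n^{-7\gamma},\qquad\|W_aG^{(U)}M_x\|^2\lesssim R.
\end{equation}
Every singleton is separated. For $G':=G^{(x)}$ we have in addition
\begin{equation}\label{eq:minor3}
|G'_{bb'}|\lesssim1,\qquad\|W_aG'e_b\|^2\lesssim\psi,\qquad|M_x^\T G'e_b|^2\lesssim n^{-8\gamma}.
\end{equation}
The bounds \eqref{eq:minor1}--\eqref{eq:minor3} depend only on the spins of edges that avoid the removed vertices.

\smallskip\noindent\emph{Step 2: most vertices are typical.}
Call $x$ \emph{typical} if
$$
\bigl|1/G_{xx}+z_t+t(S\diag G)_x\bigr|\le\ell^{-1/4}.
$$
We claim that, with overwhelming probability, either $\cW$ fails or each $N(a)$ contains at most $\ell^{-1/4}D$ atypical vertices.

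Fix a $k$-set $U$. If $\cW$ holds, $U$ is separated and $x\in U$ is atypical, then \eqref{eq:schur} and \eqref{eq:sep} show that
$$
Y_x:=H_x^\T G^{(U)}H_x-t(S\diag G^{(U)})_x
$$
has modulus at least $\ell^{-1/4}/2$. Condition on the spins of edges that avoid $U$, and suppose that \eqref{eq:minor1} and \eqref{eq:minor2} hold. The variables $Y_x$, $x\in U$, are then independent. Moreover,
$$
Y_x=\sum_b(X_{xb}^2-tS_{xb})G^{(U)}_{bb}+\sum_{b\ne b'}X_{xb}X_{xb'}G^{(U)}_{bb'}+2X_x^\T G^{(U)}M_x+M_x^\T G^{(U)}M_x .
$$
The four terms have second moments $O(h_1^2)$, $O(\rho)$, $O(R)$ and $O(n^{-14\gamma})$, so $\E|Y_x|^2\lesssim1/\ell$. By Chebyshev's inequality, the probability that $\cW$ holds and that $U$ is a separated set of atypical vertices is at most $(C\ell^{-1/2})^k$.

On $\cW$, each $x$ has at most $2\psi n^{2\gamma}D$ vertices $y\in N(a)$ with $|G_{xy}|>n^{-\gamma}$. If $N(a)$ has more than $\ell^{-1/4}D$ atypical vertices, greedy selection thus produces at least $(\ell^{-1/4}D/2)^k$ ordered separated $k$-tuples of them. By Markov's inequality, this has probability at most $(2C\ell^{-1/4})^k$. The claim follows.

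\smallskip\noindent\emph{Step 3: the averaged law.}
Put $\zeta:=S\diag G-\omega\mathbf 1$, so that $\|\zeta\|_\infty\le2\delta$. Since $z_t+t\omega=-1/\omega+i\eta_*$, every typical $x$ satisfies
$$
G_{xx}=\omega+t\omega^2\zeta_x+O(\|\zeta\|_\infty^2+\ell^{-1/4}).
$$
Averaging and using Step 2 gives $\zeta=t\omega^2S\zeta+O(\|\zeta\|_\infty^2+\ell^{-1/4})$. For small $\delta$, Lemma~\ref{lem:stab} yields $\|\zeta\|_\infty\lesssim\ell^{-1/4}$. Thus $G_{xx}=\omega+O(\ell^{-1/4})$ for every typical $x$, and the first conclusion follows.

\smallskip\noindent\emph{Step 4: every vertex.}
Fix $x$, and let $G'=G^{(x)}$. Put $\mathcal N:=\{b\in N(x):|G'_{bb}-\omega|>\ell^{-1/5}\}$. Steps 1--3 give $|\mathcal N|\lesssim\ell^{-1/4}D$. This bound also depends only on the minor. Condition on the minor, and suppose that this bound and \eqref{eq:minor1}--\eqref{eq:minor3} hold. The remaining statements hold with overwhelming conditional probability.

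The sum $\sum_{b\in\mathcal N}X_{xb}^2$ has mean $O(\ell^{-1/4})$ and independent terms of size $O(1/\ell)$. By Chernoff's bound, it exceeds $y:=(\log\ell)^{-1/2}$ with probability at most $(C\ell^{-1/4}/y)^{y\ell/C}$, which is smaller than any power of $1/n$. On \eqref{eq:deg} we therefore have $\sum_bX_{xb}^2G'_{bb}=\omega\tilde d_x+o(1)$. Lemma~\ref{lem:ld} gives, for all $a$ and all $y\in V$,
$$
\sum_{b\ne b'}X_{xb}X_{xb'}G'_{bb'}=o(1),\quad X_x^\T G'M_x=o(1),\quad X_x^\T G'e_y=o(1),\quad\|W_aG'X_x\|=o(\psi^{1/2}).
$$
For the last estimate, apply the lemma to the vectors $W_aG'e_b/(C\psi^{1/2})$. Their mean square norm over $b\in N(x)$ is $O(\rho/\psi)=O(n^{-\gamma})$.

Now \eqref{eq:schur} and \eqref{eq:minor2} give $-1/G_{xx}=z_t+\omega\tilde d_x+o(1)$. Formula \eqref{eq:column} and \eqref{eq:minor3} give $G_{xy}=o(1)$ for $y\ne x$. Since $\|W_ae_x\|^2\lesssim R$, the same formula and \eqref{eq:minor2} give $\|W_au_x\|=o(\psi^{1/2})$. A union bound over $x$ completes the proof.
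\end{proof}

\section{The energy inequality}\label{sec:energy}

Throughout this section the state is good, and $h=h_t$ and $\nu=\nu_t$. For a function of the time and the spins, $\Delta_e$ denotes the change caused by flipping $e$. The generator is $\cA:=\partial_t+\nu\sum_e\Delta_e$.

Ward's identity gives $\|u_a\|^2\le K/\eta$ and $\|W_aG\|^2\le\Xi/\eta$. For $g,g'\in\cP$, Ward's identity and convexity in $g$ and $g'$ give
\begin{equation}\label{eq:basic}
\begin{gathered}
\|\hat g^{1/2}u_a\|^2=(Tg)_a\le\theta,\qquad\sum_a(Tg)_a\le\frac K\eta,\qquad\|\hat g^{1/2}G\hat g'^{1/2}\|\le\theta,\qquad\|\hat g^{1/2}G\|^2\le\frac\theta\eta,\\
\|\bar G\hat gG\|_\HS=\frac1\eta\|\hat g^{1/2}(\im G)\hat g^{1/2}\|_\HS\le\frac{\Phi^{1/2}}\eta .
\end{gathered}
\end{equation}

\subsection{The effect of one flip}

Flipping $e=\{a,b\}$ adds $V_e:=-h\sigma_e(e_ae_b^\T+e_be_a^\T)$ to $H_t$. Regard $V_e$ as a $2\times2$ matrix, and let $G_e$ be the corresponding block of $G$. The resolvent identity gives
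\begin{equation}\label{eq:jump}
\Delta_eG=-\sum_{i,j\in e}\Gamma_{ij}u_iu_j^\T,\qquad
\Gamma=\Gamma_e:=(I+V_eG_e)^{-1}V_e=V_e-V_eG_eV_e+O(h^3).
\end{equation}

\begin{lemma}[Drift of the resolvent]\label{lem:drift}
We have $\cA G=G\cD G$, where $\cD$ is symmetric, $|\cD_{aa}|\le2\delta$, and $|\cD_{ab}|\le2\delta S_{ab}$ for $a\ne b$. In particular, $\|\cD\|\le4\delta$.
\end{lemma}

\begin{proof}
Since $\partial_tH_t=-\nu\sum_eV_e$ and $\dot z_t=-\omega$, the identity holds with $\cD=\nu\sum_e(V_e-\Gamma_e)-\omega I$. Using \eqref{eq:jump} and $\nu h^2=1/D$, we find
$$
\cD_{aa}=(S\diag G)_a-\omega+O(h),\qquad\cD_{ab}=S_{ab}\bigl(G_{ab}+O(h)\bigr).\qedhere
$$
\end{proof}

\begin{lemma}[A Nash-type inequality]\label{lem:nash}
Every real vector $r$ satisfies
$$
\ip r{Q^{-1}r}\lesssim_\delta\eta\Phi\|r\|_1^2+\|r\|^2.
$$
Moreover, $Q+\Delta_eQ\succeq Q/2$ for every $e$.
\end{lemma}

\begin{proof}
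For a real vector $w$, put $w'_a:=(SPw)_a/(Sv)_a$ and $w'':=w-w'$. Cauchy--Schwarz gives $|\ip{PS_a}w|^2\le\eta\Phi\,Q(w)$, so $\|w'\|_\infty^2\lesssim\eta\Phi\,Q(w)$. Jensen's inequality gives
$$
\|w''\|^2\le K\sum_{a,b,x}S_{ab}P_{bx}(w_a-w_x)^2\lesssim\cE(w)+\Lambda(w)\lesssim_\delta Q(w).
$$
The first claim follows from $\ip r{Q^{-1}r}=\sup_w\ip rw^2/Q(w)$. The same decomposition gives $\|\hat wu_i\|^2\lesssim\|w'\|_\infty^2/\eta+\|w''\|^2\lesssim_\delta Q(w)$. By \eqref{eq:jump}, $\eta\|[\hat w,\Delta_eG]\|_\HS^2\lesssim_\delta h^2Q(w)$. The commutator formula for $\Lambda$ now proves the second claim.
\end{proof}

\subsection{Sources and potentials}

We consider pairs of real vectors $(g,f)$ of two types:
$$
\text{type I: } g\in\cP,\ f=0;\qquad\qquad\text{type II: } g=0,\ \|f\|_\infty\le1/n.
$$
The potential and the energy of such a pair are
$$
w:=Q^{-1}(Pg+f),\qquad F:=\ip g{Tg}+Q(w)/\eta .
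$$
Thus $\Phi$ is the maximum of $F$ over pairs of type I. Put $F_*:=\Phi$ for type I and $F_*:=F$ for type II. In both cases
\begin{equation}\label{eq:Qw}
\Lambda(w)+\delta\cE(w)+\lambda\|w\|^2=Q(w)\le\eta F_*.
\end{equation}

\begin{lemma}[Bounds on the potential]\label{lem:pot}
For both types, $\|w\|_\infty\lesssim_\delta\eta\theta$ and $F_*\lesssim\theta$. For type I, we also have $w\ge0$ and
$$
\|Sw\|_\infty+\|SPw\|_\infty+\|Pg\|^2+\ip{Pg}{Pw}\lesssim\eta\Phi .
$$
\end{lemma}

\begin{proof}
Consider type I. We have $w\ge0$, and coordinatewise
\begin{equation}\label{eq:pot}
(v+\delta+\lambda)w=Pg+Pw+\delta Sw .
\end{equation}
Cauchy--Schwarz gives $(SPw)_a=\ip{PS_a}{Q^{-1}Pg}\le\eta\Phi$, and $SPg\le2\eta\Phi$. Applying $S$ to \eqref{eq:pot} yields $(K^{-1}+\delta)Sw\le3\eta\Phi+\delta S^2w$. Hence $\|Sw\|_\infty\le3K\eta\Phi$.

At a maximum point $x$ of $w$, we have $(Pw)_x\le v_xw_x$. So \eqref{eq:pot} gives $\delta w_x\le\eta\theta+\delta(Sw)_x$, which bounds $\|w\|_\infty$. The bound on $\|Pg\|^2$ follows from $\|Q\|\lesssim1$. Finally, \eqref{eq:pot} gives $Pw\le(K+2)w$, and $\ip{Pg}w=Q(w)\le\eta\Phi$.

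For type II, we have $|f|\le Kv/n=Kn^{-1}\sum_aPS_a$ coordinatewise. Since $Q^{-1}$ has nonnegative entries, $|w|$ is at most $K$ times an average of type I potentials, and $F\le K^2\Phi$.
\end{proof}

\subsection{Drift and fluctuations of the energy}

\begin{proposition}[Energy inequality]\label{prop:energy}
Let $\delta$ be small enough. At a good state, for both types of pairs,
\begin{equation}\label{eq:energy}
\cA F\le\frac{s+C\sqrt\delta}{\eta^2}\sum_x\frac{f_x^2}{v_x}+\frac{C\sqrt\delta\,F_*}\eta+\frac{C_\delta\theta^{3/2}}\eta .
\end{equation}
Moreover, $\max_e|\Delta_eF|\lesssim_\delta\theta^2$ and $\nu\sum_e|\Delta_eF|^2\lesssim_\delta\theta^3/\eta$.
\end{proposition}

It is essential that $C$ does not depend on $\delta$. In the proof, all terms containing $g$ are absent for type II.

\begin{proof}
\emph{Step 1: a variational formula.}
For matrices $Y$ and $Y'$, define
$$
\cB(Y,Y'):=\re\sum_{x,y}k_{xy}Y_{xy}\overline{Y'_{xy}},\qquad
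k_{xy}:=g_xg_y+g_xw_y+w_xg_y-\tfrac12(w_x-w_y)^2 .
$$
The potential $w$ maximizes the concave quadratic function
$$
w\longmapsto\cB(G,G)+\eta^{-1}\bigl(2\ip fw-\delta\cE(w)\bigr)-\delta\eta_*\eta^{-2}\|w\|^2,
$$
and the maximum is $F$. We may therefore hold $w$ fixed when computing $\partial_tF$. For a flip, completing the square gives
\begin{equation}\label{eq:DF}
\Delta_eF=2\cB(\Delta_eG,G)+\cB(\Delta_eG,\Delta_eG)+J_e,\qquad
J_e:=\eta^{-1}\ip r{(Q+\Delta_eQ)^{-1}r},
\end{equation}
where $r_y:=\sum_x(\Delta_eP)_{xy}(g_x+w_x-w_y)$. Since $\dot\eta=-s$, Lemma~\ref{lem:drift} gives
\begin{equation}\label{eq:AF}
\cA F=2\cB(G\cD G,G)+\nu\sum_e\cB(\Delta_eG,\Delta_eG)+\nu\sum_eJ_e+\frac s{\eta^2}\bigl(2\ip fw-\delta\cE(w)-2\lambda\|w\|^2\bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: the size of a jump.}
Let $\cC:=[\hat w,G]$. Its columns are $\cC_a=(\hat w-w_a)u_a$. By \eqref{eq:Qw} and Lemma~\ref{lem:pot},
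$$
\|\cC\|_\HS^2\le2F_*,\qquad\|\cC\|\lesssim_\delta\theta .
$$
For an edge $e$, set
$$
\beta_e:=\eta\sum_{i\in e}\bigl(\|\bar G\hat gu_i\|^2+\|\bar\cC u_i\|^2\bigr)
+\sum_{i,j\in e}\Bigl((Tg)_i(Tg+Tw)_j+\bigl\|[\hat w,u_iu_j^\T]\bigr\|_\HS^2\Bigr).
$$
We claim that
\begin{equation}\label{eq:beta}
\max_e\beta_e\lesssim_\delta\theta^2,\qquad\frac1D\sum_e\beta_e\lesssim_\delta\frac{F_*}\eta .
\end{equation}
The first bound follows from \eqref{eq:basic} and $\|w\|_\infty\lesssim_\delta\eta\theta$. For the second, the first group of terms sums to $\eta\|\bar G\hat gG\|_\HS^2+\eta\|\bar\cC G\|_\HS^2\lesssim F_*/\eta$. The products sum to $O(\|Tg\|^2+\ip{Tg}{Tw}+\ip{Tg}{STw})$, which is $O(\Phi/\eta)$ by Lemma~\ref{lem:pot}. For the commutators, use \eqref{eq:Qw} and
$$
\bigl\|[\hat w,u_iu_j^\T]\bigr\|_\HS^2\lesssim\eta^{-1}(\|\cC_i\|^2+\|\cC_j\|^2)+\eta^{-2}(w_i-w_j)^2 .
$$

Cauchy--Schwarz with the weights $|k_{xy}|$ gives $|\cB(u_iu_j^\T,u_{i'}u_{j'}^\T)|\lesssim\beta_e$ whenever $i,j,i',j'\in e$. Thus \eqref{eq:jump} gives, for $e=\{a,b\}$,
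\begin{equation}\label{eq:quad}
\cB(\Delta_eG,\Delta_eG)=2h^2\bigl(\cB(u_au_b^\T,u_au_b^\T)+\cB(u_au_b^\T,u_bu_a^\T)\bigr)+O(h^3\beta_e)=O(h^2\beta_e).
\end{equation}
The weight $k_{xy}$ is the symmetrization of $g_xg_y+w_y(2g_x+w_x-w_y)$. Hence
$$
\cB(\Delta_eG,G)=-\re\sum_{i,j\in e}\Gamma_{ij}\,u_j^\T\bigl(\hat g\bar G\hat g+\hat w(2\bar G\hat g-\bar\cC)\bigr)u_i,
$$
and \eqref{eq:basic} gives
\begin{equation}\label{eq:lin}
|\cB(\Delta_eG,G)|\lesssim_\delta h\theta^{3/2}\sum_{i\in e}(Tg)_i^{1/2}+h\theta\beta_e^{1/2}.
\end{equation}

To bound $J_e$, put $Z:=\bar G\hat g-\bar\cC$. Define $Z'$ in the same way, with $\Delta_eG$ in place of $G$. Then
$$
r_y=-\eta\re\sum_{i,j\in e}\Gamma_{ij}\,u_j(y)\,\bigl((2Z+Z')u_i\bigr)_y .
$$
For $i\in e$ we have $\|Zu_i\|^2\lesssim\beta_e/\eta$. Expanding $Z'$ by \eqref{eq:jump} gives $\|Z'u_i\|^2\lesssim h^2\beta_e/\eta$. Since $\Gamma_{aa}$ and $\Gamma_{bb}$ are $O(h^2)$ and $\|u_j\|_\infty\le K$, it follows that
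$$
\|r\|_1^2\lesssim h^2\beta_e,\qquad
\|r\|^2\lesssim\eta^2h^2\sum_y\bigl(T_{by}|(Zu_a)_y|^2+T_{ay}|(Zu_b)_y|^2\bigr)+\eta h^4\beta_e .
$$
Lemma~\ref{lem:nash} now gives $J_e\lesssim_\delta h^2\beta_e$. When we sum over edges, we can average $T_{by}$ over $b\in N(a)$ and use $(ST)_{ay}\le\theta$. This gives the better bound
\begin{equation}\label{eq:J}
\nu\sum_eJ_e\lesssim_\delta\frac{\Phi F_*}\eta+\eta\theta\|ZG\|_\HS^2+\frac{h^2F_*}\eta\lesssim_\delta\frac{\theta^2+h^2F_*}\eta .
\end{equation}
The two claims about $\Delta_eF$ follow from \eqref{eq:DF}, \eqref{eq:beta}--\eqref{eq:lin} and $J_e\lesssim_\delta h^2\beta_e$.

\smallskip\noindent\emph{Step 3: the term containing $\cD$.}
We show that
\begin{equation}\label{eq:Dterm}
|\cB(G\cD G,G)|\le\frac{C\delta F_*}\eta+\frac{C\delta\cE(w)}{\eta^2}+\frac{C_\delta\theta^{3/2}}\eta .
\end{equation}
H\"older's inequality for Schatten norms gives $\|\hat g^{1/2}G\cD G\hat g^{1/2}\|_\HS\le\|\cD\|\,\|\bar G\hat gG\|_\HS$. So the weight $g_xg_y$ contributes at most $4\delta\Phi/\eta$.

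The weight $g_xw_y$ contributes $\re\tr(\bar G\hat gG\cD G\hat w)$, and so does $w_xg_y$. Split $w=Sw+(w-Sw)$. The positive matrix $\bar G\hat gG$ has trace at most $K/\eta$. Also $\|w-Sw\|^2\le2\cE(w)$, and $\|G\hat y\|_\HS^2\le K\|y\|^2/\eta$ for every vector $y$. The contribution is therefore at most
$$
C\delta\Bigl(\frac{\|Sw\|_\infty}{\eta^2}+\frac{\Phi^{1/2}}\eta\cdot\frac{\cE(w)^{1/2}}{\eta^{1/2}}\Bigr)\le C\delta\Bigl(\frac\Phi\eta+\frac{\cE(w)}{\eta^2}\Bigr).
$$

The remaining weight contributes $-\frac12\re\tr([\hat w,G\cD G]\cC^*)$, and
$$
[\hat w,G\cD G]=\cC\cD G+G\cD\cC+G[\hat w,\cD]G.
$$
The first two terms give $O(\delta F_*/\eta)$. For the third, \eqref{eq:basic} gives
$$
\sum_{a,b}S_{ab}|(G\cC^*G)_{ba}|^2\le\frac\theta\eta\|\cC^*G\|_\HS^2\lesssim\frac{\theta^2}{\eta^3}.
$$
Since $|[\hat w,\cD]_{ab}|\le S_{ab}|w_a-w_b|$, the third term gives $O(\cE(w)^{1/2}\theta\eta^{-3/2})=O_\delta(\theta^{3/2}/\eta)$. This proves \eqref{eq:Dterm}.

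\smallskip\noindent\emph{Step 4: the crossed term.}
We show that
\begin{equation}\label{eq:cross}
\sum_{a,b}S_{ab}\bigl|\cB(u_au_b^\T,u_bu_a^\T)\bigr|\lesssim_\delta\theta^{3/2}/\eta .
\end{equation}
Put $\mathsf a_{ab}:=\ip{\hat gu_a}{u_b}$, $\mathsf b_{ab}:=\ip{\cC_a}{u_b}$ and $\mathsf c_{ab}:=\ip{u_a}{u_b}=\im G_{ab}/\eta$. Write $w_x-w_y=(w_x-w_a)-(w_y-w_a)$ in the weight $k_{xy}$. Omitting the indices $a,b$, we obtain
$$
\cB(u_au_b^\T,u_bu_a^\T)=|\mathsf a|^2+2\re\bigl[\bar{\mathsf a}(\mathsf b+w_a\mathsf c)\bigr]+|\mathsf b|^2-\re\bigl[\bigl(\ip{\cC_a}{\cC_b}+(w_b-w_a)\mathsf b\bigr)\bar{\mathsf c}\bigr].
$$
By \eqref{eq:basic},
$$
\sum_{a,b}S_{ab}|\mathsf a_{ab}|^2\le\theta^2\sum_a(Tg)_a\lesssim\frac{\theta^2}\eta,\qquad
\sum_{a,b}S_{ab}|\mathsf b_{ab}|^2\le\frac\theta\eta\|\cC\|_\HS^2\lesssim\frac{\theta^2}\eta,\qquad
\sum_bS_{ab}|\mathsf c_{ab}|\le\frac{\theta^{1/2}}\eta .
$$
The first two bounds handle the terms without $\mathsf c$. The third handles $w_a\bar{\mathsf a}\mathsf c$ and $\ip{\cC_a}{\cC_b}\bar{\mathsf c}$, because
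$$
|w_a\mathsf a_{ab}|\lesssim_\delta\eta\theta\bigl((Tg)_a+(Tg)_b\bigr),\qquad|\ip{\cC_a}{\cC_b}|\le\|\cC_a\|^2+\|\cC_b\|^2 .
$$
For the last term, use $|\mathsf c_{ab}|\le K/\eta$ and Cauchy--Schwarz. Its sum is $O(\eta^{-1}\cE(w)^{1/2}\theta\eta^{-1/2})=O_\delta(\theta^{3/2}/\eta)$. This proves \eqref{eq:cross}.

\smallskip\noindent\emph{Step 5: the main term.}
Define $\varphi_a:=(P(g+w))_a/v_a$, and write $\|y\|_v^2:=\sum_av_ay_a^2$. Since $k_{xy}=(g+w)_x(g+w)_y-\frac12w_x^2-\frac12w_y^2$,
$$
\eta^2\sum_{a,b}S_{ab}\cB(u_au_b^\T,u_au_b^\T)
=\sum_a(Sv)_a\bigl(v_a\varphi_a^2-(Pw^2)_a\bigr)-\frac12\sum_{a,b}S_{ab}v_av_b(\varphi_a-\varphi_b)^2 .
$$
The last term is at most $-K^{-2}\cE(\varphi)$. In the first sum, use the identity
$$
v_a\varphi_a^2-(Pw^2)_a=v_a(\varphi_a-w_a)^2+2w_a(Pg)_a-\sum_xP_{ax}(w_x-w_a)^2 .
$$
Each of its three terms has a fixed sign, and $|(Sv)_a-s|\le\delta$. Add $\eta^2$ times the last term of \eqref{eq:AF}, and use $\ip{Pg+f}w=Q(w)$. The terms $2s\ip{Pg+f}w$, $-2s\Lambda(w)$ and $-2s\lambda\|w\|^2$ add up to $2s\delta\cE(w)$. The total is thus at most
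$$
(s+\delta)\|\varphi-w\|_v^2+4\delta Q(w)+s\delta\cE(w)-K^{-2}\cE(\varphi).
$$
Insert this bound and \eqref{eq:beta}, \eqref{eq:quad} and \eqref{eq:J}--\eqref{eq:cross} into \eqref{eq:AF}. Since $C_\delta h\le\delta$ for large $n$, we get
\begin{equation}\label{eq:almost}
\cA F\le\frac{(s+\delta)\|\varphi-w\|_v^2+C\delta\cE(w)-K^{-2}\cE(\varphi)}{\eta^2}+\frac{C\delta F_*+C_\delta\theta^{3/2}}\eta .
\end{equation}
Now
$$
\cE(\varphi)\ge\sqrt\delta\,\cE(\varphi)\ge\sqrt\delta\bigl(\tfrac12\cE(w)-2K\|\varphi-w\|_v^2\bigr).
$$
For small $\delta$ this absorbs $C\delta\cE(w)$, at the cost of replacing $s+\delta$ by $s+C\sqrt\delta$. Finally, the equation for $w$ gives
$$
\hat v(\varphi-w)=Pg-\Lambda w=\delta(I-S)w+\lambda w-f,\qquad\|\delta(I-S)w+\lambda w\|^2\le4\delta Q(w).
$$
Hence $\|\varphi-w\|_v^2\le(1+\sqrt\delta)\sum_xf_x^2/v_x+C\sqrt\delta\,Q(w)$. Together with \eqref{eq:Qw} and \eqref{eq:almost}, this proves \eqref{eq:energy}.
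\end{proof}

\section{Proof of the local law and delocalization}\label{sec:deloc}

Let $t_*$ be the infimum of the times at which the state is not good, with $t_*=\infty$ if there are none. The conditions defining a good state are closed. So the left limit of the state is good at every time $t\le t_*\wedge1$, and the estimates of Section~\ref{sec:energy} also apply to a jump at $t_*$.

By Proposition~\ref{prop:energy}, \eqref{eq:freedman} and \eqref{eq:scales}, each fixed pair $(g,f)$ satisfies
\begin{equation}\label{eq:integral}
F_t\le F_0+C_\delta n^{-5\gamma}R+\int_0^t\Bigl(\frac{s+C\sqrt\delta}{\eta^2}\sum_x\frac{f_x^2}{v_x}+\frac{C\sqrt\delta\,F_*}\eta\Bigr)dt'
\qquad(t\le t_*\wedge1)
\end{equation}
with overwhelming probability. We take $\delta$ so small that the Gronwall factors below, which are at most $(2n)^{C\sqrt\delta}$, do not exceed $n^{\gamma/4}$.

\begin{lemma}[Propagation]\label{lem:prop}
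With overwhelming probability, $\Phi\le\rho/4$ and $\Xi\le\theta/2$ for all $t\le t_*\wedge1$.
\end{lemma}

\begin{proof}
Take the maximum of \eqref{eq:integral} over the at most $n^2$ pairs of type I. Lemma~\ref{lem:init} and Gronwall's inequality give $\Phi\lesssim_\delta n^{\gamma/4}R=o(\rho)$.

Next put $Y:=W_aGW_b^\T$. Lemma~\ref{lem:drift} gives $\|\cA Y\|\le4\delta\,\Xi/\eta$. By \eqref{eq:jump}, we have $\|\Delta_eY\|\lesssim\psi$ and
$$
\nu\sum_e\Delta_eY(\Delta_eY)^*\preceq C\psi\sum_i(W_au_i)(W_au_i)^*=C\psi\,W_aG\bar GW_a^\T\preceq\frac{C\psi\theta}\eta I.
$$
The same bound holds with the factors in the other order. By \eqref{eq:freedman}, the martingale part of $Y$ is $O((\psi\theta)^{1/2}\ell^3)=O(n^{-\gamma/2}\ell^3\theta)$. Taking the maximum over $a,b$ and applying Gronwall's inequality gives $\Xi=o(\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Work on the event of Lemma~\ref{lem:deg}, which does not depend on the spectral parameter. Intersect it with the event of Lemma~\ref{lem:prop} and with the events of Proposition~\ref{prop:static} at all grid times. The latter events have overwhelming probability.

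Suppose $t_*\le1$. By Lemma~\ref{lem:init}, $t_*>0$. A flip from a good state changes each entry of $G$ by $O(h)$, and it changes each $\|W_au_x\|$ by $O(h\psi^{1/2})$. Together with Lemma~\ref{lem:prop}, this shows that the resolvent bounds defining $\cW$ hold at time $t_*$ with room to spare.

There is a grid time $t'$ within $n^{-30}$ of $t_*$ that has the same spins. Since $\|\partial_tH_t\|\le n^7$ and $\eta\ge1/n$, we have $\|G_{t'}-G_{t_*}\|\le n^{-20}$. So $\cW$ holds at $t'$. Proposition~\ref{prop:static} and the choice of $K$ then show that all inequalities defining a good state are strict at $t_*$. By right-continuity, this contradicts the definition of $t_*$.

Hence $t_*=\infty$, and $\cW$ holds at time one. Proposition~\ref{prop:static} and Lemma~\ref{lem:deg} give the theorem at $E+i\eta_*$. A union bound gives it on an $n^{-10}$-net of the spectral domain. It extends to the whole domain because $G$ is $n^2$-Lipschitz there and $R(\eta')/R(\eta)$ lies between $1$ and $\eta/\eta'$.
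\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deloc}]
Take $\eta=n^{\varepsilon/2}/\min\{n,m^2\}$ if $d=1$, and $\eta=n^{\varepsilon/2-1}$ if $d\ge2$. By Lemma~\ref{lem:torus}, both $R(\eta)$ and the left side of \eqref{eq:mean} are $O(n^{-\varepsilon/4})$. So Theorem~\ref{thm:local} applies with $\varepsilon/5$ in place of $\varepsilon$. If $H\chi=E\chi$ with $|E|\le2-\kappa$ and $\|\chi\|=1$, the spectral theorem gives
$$
|\chi(x)|^2\le\eta\im G_{xx}(E+i\eta)\lesssim\eta .\qedhere
$$
\end{proof}

\section{Quantum mixing}\label{sec:mix}

We now use a source of type II. In contrast to the previous section, the leading constant in \eqref{eq:energy} matters.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Put
$$
\eta_*:=n^{-\varepsilon}m^2/n^2,\qquad f:=(\mathbf 1_B-|B|/n)/n.
$$
Lemma~\ref{lem:torus} gives $R\lesssim1/(n\eta_*)\le n^{-\varepsilon}$. The preceding sections therefore apply with $\varepsilon/5$ in place of $\varepsilon$, so that $\gamma=\varepsilon/100$. They also apply with any fixed $\kappa'\in(0,\kappa]$ in place of $\kappa$.

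\smallskip\noindent\emph{Step 1: a fixed energy.}
Fix $|E|\le2-\kappa'$. Work on the event that $t_*=\infty$ and that \eqref{eq:integral} holds for the pair $(0,f)$. Since $f\perp\mathbf 1$ and $Q\succeq\delta\cE+\lambda I$, the gap estimate in Lemma~\ref{lem:torus} gives
$$
F_0\lesssim_\delta\frac{n^2}{m^2}\|f\|^2\le\frac{n^{-\varepsilon}}{n\eta_*}.
$$
At a good state $\sum_x|v_x-s|\le\delta n$, so
$$
(s+C\sqrt\delta)\sum_xf_x^2/v_x\le\|f\|^2+C\sqrt\delta/n.
$$
Apply Gronwall's inequality to \eqref{eq:integral}. With $a=C\sqrt\delta$, it gives
$$
F_1\le\frac{o(1)}{n\eta_*}+\Bigl(\|f\|^2+\frac{C\sqrt\delta}n\Bigr)\int_0^1\Bigl(\frac{\eta_t}{\eta_*}\Bigr)^a\frac{dt}{\eta_t^2}.
$$
The integral is at most $1/(s(1-a)\eta_*)$. Hence, at time one,
$$
\ip f{Q^{-1}f}=\eta_*F_1\le\|f\|^2/s+C\sqrt\delta/n .
$$
On the other hand, $\ip f{Q^{-1}f}\ge2\|f\|^2/s-Q(f)/s^2$, and $Q(f)\le s\|f\|^2-\ip f{Pf}+C\delta/n$. Combining these three inequalities gives
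\begin{equation}\label{eq:fPf}
n\ip f{Pf}\le C\sqrt\delta .
\end{equation}
A net argument shows that, with high probability, \eqref{eq:fPf} holds for all $|E|\le2-\kappa'$.

\smallskip\noindent\emph{Step 2: integration over the energy.}
At every energy, $n\ip f{Pf}\le n^{-1}\sum_xv_x$. The integral of the right side over $\mathbb R$ equals $\pi$. By Theorem~\ref{thm:local}, its integral over $|E|\le2-\kappa'$ tends to $\int_{|E|\le2-\kappa'}\im\omega\,dE$, which tends to $\pi$ as $\kappa'\to0$.

With $\tau_0:=1/(2\eta_*)$, Plancherel's identity gives $\Pi_{\tau_0}=\pi^{-1}\int P\,dE$. Use \eqref{eq:fPf} for $|E|\le2-\kappa'$ and the bound above elsewhere. Letting $n\to\infty$, then $\delta\to0$, and then $\kappa'\to0$, we obtain
\begin{equation}\label{eq:Pi}
n\ip f{\Pi_{\tau_0}f}\longrightarrow0\quad\text{in probability.}
\end{equation}

\smallskip\noindent\emph{Step 3: later times.}
Let $E_i$ be the eigenvalue of $\chi_i$. For every real vector $y$,
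$$
\ip y{\Pi_\tau y}=\sum_{i,j}\frac{|\ip{\chi_i}{\hat y\chi_j}|^2}{1+\tau^2(E_i-E_j)^2}.
$$
Thus $0\preceq\Pi_\tau\preceq\Pi_{\tau_0}\preceq I$ for $\tau\ge\tau_0$, and so $n\|\Pi_\tau f\|^2\le n\ip f{\Pi_{\tau_0}f}$. Since $\Pi_\tau\mathbf 1=\mathbf 1$, the left side is the first average in the theorem. The terms with $i=j$ in $n\ip f{\Pi_{\tau_0}f}$ form the second average. Both claims now follow from \eqref{eq:Pi}.
\end{proof}

\section{Open problems}\label{sec:open}

\paragraph{The localized side.}
Are the bulk eigenvectors of $G(n,p,m)$ localized on the scale $m^{2+o(1)}$ when $m\le n^{1/2-\varepsilon}$? The proof in \cite{Drogin} uses regularity of the entry distribution, which Bernoulli entries lack.

\paragraph{Bounded degree.}
Proposition~\ref{prop:energy} needs the entries $h$ to be small, but it needs no rate of decay. The logarithmic degree is used to keep every diagonal resolvent entry under control. Are most eigenvectors delocalized when the expected degree is a large constant?

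\paragraph{Finer statistics.}
For $m\ge n^{1/2+\varepsilon}$, one expects every bulk eigenvector to equidistribute and the local eigenvalue statistics to be those of the Gaussian orthogonal ensemble. It would also be interesting to strengthen Theorem~\ref{thm:mix} to mixing in total variation, with a matching lower bound on the time.

\end{document}
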